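# Sylvester's problem for n points and a Brunn principle for convex position

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$, the probability that $n$ uniform random points of a planar convex body are in convex position is smallest exactly for triangles and largest exactly for ellipses. This was known for $n=4$ (Blaschke) and $n=5$ (Marckert–Rahmani), and conjectured for $n\ge 6$. We prove the upper bound in every dimension and for every factorial moment of the number of vertices. We also prove a version for random $s$-concave functions.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent uniform points in a convex body $K\subset\mathbb R^d$. Let $P_{n,k}(K)$ be the probability that $X_1,\dots,X_k$ are all vertices of $\operatorname{conv}\{X_1,\dots,X_n\}$. If $N_n$ is the number of vertices, then
$$\mathbb E\binom{N_n}{k}=\binom nkP_{n,k}(K).$$
In particular, $P_n=P_{n,n}$ is the probability of convex position. These functionals are affine invariant and continuous in $K$. Sylvester's problem asks for the extremizers of $P_n$.

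### Previous results

In the plane, the conjectured answer is
$$P_n(\text{triangle})\le P_n(K)\le P_n(\text{disc}).\tag{1}$$
Blaschke [2] proved (1) for $n=4$ in 1917. Marckert and Rahmani [8] proved it for $n=5$ and proposed to obtain the general case by Steiner symmetrization and shaking. The case $n\ge6$ remained open; see [7, §1.1]. Valtr [13] computed the left side, Marckert [6] gave a formula for the right side, and Bárány [1] determined $\lim n^2P_n(K)^{1/n}$.

In $\mathbb R^d$, Groemer [5] proved that ellipsoids are the only minimizers of the normalized expected volume of a random polytope. Equivalently, they are the only maximizers of $P_{n,1}$. This settles the maximum of $P_n$ only for $n=d+2$.

Groemer's argument has grown into a theory of stochastic isoperimetric inequalities, based on convexity along shadow systems [4, 9]. Pivovarov and Rebollo Bueno [11] extended this theory to $s$-concave functions, asking what more can be said in the presence of concavity. The rearrangement inequality behind these results holds for arbitrary densities, so it cannot apply to $P_n$ in general: points of a thin annulus are in convex position with probability close to one. We prove a different form of Brunn's principle, in which convexity of the support is essential.

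### New results

**Theorem A.** *For every $n\ge4$ and every convex body $K\subset\mathbb R^2$,*
$$\frac{2^n(3n-3)!}{((n-1)!)^3\,(2n)!}\le P_n(K)\le P_n(\text{disc}).$$
*Equality holds on the left exactly for triangles, and on the right exactly for ellipses.*

The left side is Valtr's value for the triangle.

**Theorem B.** *Let $d\ge2$, $n\ge d+2$ and $1\le k\le n$. Every convex body $K\subset\mathbb R^d$ satisfies*
$$P_{n,k}(K)\le P_{n,k}(\text{ball}),$$
*with equality exactly for ellipsoids.*

Thus ellipsoids maximize the probability of convex position in every dimension. They also maximize $\mathbb EN_n^j$ for all integers $j\ge1$, and $\mathbb Ez^{N_n}$ for all $z>1$.

For the functional version, put $\Phi_s(z)=z^s/s$ for $s\ne0$ and $\Phi_0=\log$. A function $f\ge0$ is *$s$-concave* if $\{f>0\}$ is convex and $\Phi_s\circ f$ is concave there. Following [11], sample $(X_i,Z_i)$, $i\le n$, independently and uniformly under the graph of $f$. Let $[f]_n$ be the least $s$-concave function with $[f]_n(X_i)\ge Z_i$ for all $i$.

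**Theorem C.** *Let $f$ be $s$-concave on $\mathbb R^q$, with $0<\int f<\infty$, and let $1\le k\le n$. The probability that $[f]_n(X_i)=Z_i$ for all $i\le k$ does not decrease when $f$ is replaced by its symmetric decreasing rearrangement $f^*$.*

The upper bounds (§§2–3) rest on writing a sum over upper and lower vertices as one mixed volume in twice the dimension. The lower bound (§§4–5) is a coefficientwise comparison of two polynomials. We do not address the conjecture that simplices minimize $P_n$ when $d\ge3$.

## 2. A Brunn principle for convex position

Write points of $\mathbb R^d$ as $(x,y)\in\mathbb R^{d-1}\times\mathbb R$. Let $R\subset\mathbb R^{d-1}$ be either $\{0\}$ or a closed ray from the origin. The ray is needed only for Theorem C. Let $D\subset\mathbb R^{d-1}$ be convex, with $D+R\subset D$.

Call a function *$R$-concave* if it is concave and nondecreasing in the direction of $R$. A pair $(u,\ell)$ of real functions on $D$ is *admissible* if $\ell\le u$ and both $u$ and $-\ell$ are $R$-concave.

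Fix distinct points $x_1,\dots,x_n\in D$ and a set $M\subset[n]$. Let $Q_{x,M}(u,\ell)$ be the volume of the set of
$$y\in\prod_{i=1}^n[\ell(x_i),u(x_i)]$$
for which every $z_i=(x_i,y_i)$ with $i\in M$ is a vertex of $\operatorname{conv}\{z_1,\dots,z_n\}+(R\times\{0\})$.

**Theorem D.** *The function $Q_{x,M}^{1/n}$ is concave on the cone of admissible pairs.*

The set whose volume defines $Q_{x,M}$ is generally not convex. The next lemma overcomes this. Let $\pi_S$ denote coordinate projection onto $\mathbb R^S$, with $|\pi_\emptyset A|=1$.

**Lemma 1.** *For nonempty compact convex sets $A,A'\subset\mathbb R^m$, $m\ge1$, put*
$$\langle A,A'\rangle=\sum_{S\subset[m]}|\pi_SA|\,|\pi_{[m]\setminus S}A'|.$$
*Then $\langle A,A'\rangle^{1/m}$ is jointly concave under Minkowski addition.*

*Proof.* Adding one segment at a time gives
$$\Big|sA+\sum_it_i[0,e_i]\Big|=\sum_Ss^{|S|}\,|\pi_SA|\prod_{i\notin S}t_i .$$
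Multiply this by the same formula for $A'$. The product is the volume in $\mathbb R^{2m}$ of $s(A\times A')+\sum_it_i\square_i$, where $\square_i=[0,e_i]\times[0,e_i]$. Comparing coefficients of $s^mt_1\cdots t_m$ gives
$$\langle A,A'\rangle=\frac{(2m)!}{m!}\,V\big((A\times A')[m],\square_1,\dots,\square_m\big).$$
The general Brunn–Minkowski theorem, a consequence of the Alexandrov–Fenchel inequality, says that the $m$-th root of a mixed volume is concave in a body that occupies $m$ of its slots [12, Theorem 7.4.5]. ∎

(Products of volume polynomials and coefficient extraction are familiar operations in the theory of Lorentzian polynomials [3].)

*Proof of Theorem D.* Let $B$ index the vertices of $D_0=\operatorname{conv}\{x_i\}+R$. Put $I=[n]\setminus B$ and $m=|I|$. The points $z_b$, $b\in B$, are always vertices. If $m=0$, the theorem is the Brunn–Minkowski inequality for boxes, so assume $m\ge1$.

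For $i\in I$, fix convex coefficients $c_{ib}$ with $x_i\in\sum_{b\in B}c_{ib}x_b+R$, and put
$$\mu_i=\sum_{b\in B}c_{ib}y_b .$$
This is linear in $y_B$, and admissibility gives $\ell(x_i)\le\mu_i\le u(x_i)$.

For $T\supset B$, let $e_T$ be the least $R$-concave function on $D_0$ with $e_T(x_i)\ge y_i$ for $i\in T$. Its graph is the upper boundary of $\operatorname{conv}\{z_i:i\in T\}+(R\times\{0\})$.

Fix $\omega=(u,\ell,y_B)$, with $\ell(x_b)\le y_b\le u(x_b)$. Let $Y^+(\omega)$ consist of the $y_I\in\mathbb R^I$ for which some $R$-concave function $\varphi\le u$ on $D_0$ satisfies
$$\begin{aligned}\varphi(x_b)&=y_b &&(b\in B),\\ \mu_i\le y_i&\le\varphi(x_i)&&(i\in I),\\ y_i&=\varphi(x_i)&&(i\in I\cap M).\end{aligned}\tag{2}$$
These conditions are jointly convex in $(\omega,y_I,\varphi)$. Hence $\{(\omega,y_I):y_I\in Y^+(\omega)\}$ is convex.

For $S\subset I$, we claim that $\pi_SY^+(\omega)$ is described by
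$$\mu_i\le y_i\le u(x_i)\quad(i\in S),\qquad y_i=e_{B\cup S}(x_i)\quad(i\in S\cap M).\tag{3}$$
Indeed, (2) implies (3), since $y_i\le e_{B\cup S}(x_i)\le\varphi(x_i)$. Conversely, given (3), take $\varphi=e_{B\cup S}$ and set $y_i=\varphi(x_i)$ for $i\in I\setminus S$. Then $\varphi\le u$ because $u$ is $R$-concave, and (2) holds. In particular, $Y^+(\omega)$ is nonempty and compact. Define
$$Y^-(u,\ell,y_B)=-Y^+(-\ell,-u,-y_B).$$

Now sort the configurations $y_I$ according to $S=\{i\in I:y_i>\mu_i\}$. The points of $I\setminus S$ lie on or below the graph of $e_B$, so $e_{[n]}=e_{B\cup S}$. For $i\in S$, the point $z_i$ is a vertex exactly when $y_i>e_{[n]\setminus\{i\}}(x_i)$. Outside a null set, this is the condition $y_i=e_{B\cup S}(x_i)$. The same reasoning applies to $I\setminus S$ and the lower boundary. Therefore
$$Q_{x,M}(u,\ell)=\int H(u,\ell,y_B)\,dy_B,\qquad H(\omega)=\langle Y^+(\omega),Y^-(\omega)\rangle .$$

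By Lemma 1 and monotonicity under inclusion, $H^{1/m}$ is concave. Consider the convex set
$$\Big\{(y_B,w):\ \ell(x_b)\le y_b\le u(x_b),\ \ w\in[0,H(u,\ell,y_B)^{1/m}]^m\Big\}\subset\mathbb R^n .$$
It has volume $Q_{x,M}(u,\ell)$. The set attached to a convex combination of two admissible pairs contains the corresponding Minkowski combination. The Brunn–Minkowski inequality finishes the proof. ∎

Put $\lambda=(u-\ell)/2$, $\beta=(u+\ell)/2$, and
$$F_x(t)=Q_{x,M}(t\beta+\lambda,\ t\beta-\lambda),\qquad |t|\le1 .$$
These pairs form the segment from $(-\ell,-u)$ to $(u,\ell)$. By reflection and Theorem D,
$$F_x^{1/n}\text{ is even and concave, and so }F_x(1)\le F_x(0).\tag{4}$$

## 3. Proofs of Theorems B and C

### The inequality in Theorem B

Take $R=\{0\}$ and write $K=\{(x,y):x\in D,\ \ell(x)\le y\le u(x)\}$. For any $M$ with $|M|=k$,
$$P_{n,k}(K)=|K|^{-n}\int_{D^n}Q_{x,M}(u,\ell)\,dx .\tag{5}$$
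By (4), Steiner symmetrization does not decrease $P_{n,k}$. A suitable sequence of Steiner symmetrals converges to a ball, which proves the inequality.

### Equality

Suppose $K$ is a maximizer, and take any direction as vertical. By (4) and (5), $F_x$ is constant on $[-1,1]$ for almost every $x$. We show that $\beta$ is affine on $\operatorname{int}D$. Then the midpoints of every family of parallel chords lie in a hyperplane, and $K$ is an ellipsoid by Brunn's characterization [12, §10.2].

**Case $d\ge3$.** Let $x_1,\dots,x_{n-1}$ be the vertices of a full-dimensional polytope in $\operatorname{int}D$, and let $x_n$ be in its interior. This is an open set of configurations. Choose $M\ni n$.

For $y\in\mathbb R^{n-1}$, let $w(y)$ be the length of the fibre of $\operatorname{conv}\{z_1,\dots,z_{n-1}\}$ over $x_n$. This is a seminorm. It vanishes only when $y$ is the restriction of an affine function. With $\mathbf b=(\beta(x_i))_{i<n}$,
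$$F_x(t)=\int_{\prod_{i<n}[-\lambda(x_i),\lambda(x_i)]}\big(2\lambda(x_n)-w(y+t\mathbf b)\big)\,dy .$$
Constancy forces $w(y+\mathbf b)+w(y-\mathbf b)=2w(y)$ throughout the box. Taking $y=0$ gives $w(\mathbf b)=0$. Thus $\beta$ agrees with an affine function on $x_1,\dots,x_{n-1}$ for almost every such configuration, and by continuity for all of them.

Let $c$ be a relative interior point of a segment in $\operatorname{int}D$. Make this segment an edge of a $(d-1)$-simplex in $\operatorname{int}D$, and take $c'$ near $c$ and outside the simplex. The $d$ vertices and $c'$ are in convex position. Since $n-1\ge d+1$, they extend to $n-1$ points in convex position. Hence $\beta(c')$ is given by affine interpolation from the simplex. Letting $c'\to c$ shows that $\beta$ is affine on every segment.

**Case $d=2$.** The case $k=1$ is Groemer's theorem, so let $k\ge2$. By continuity, $F_x$ is constant for all tuples of distinct points of $\operatorname{int}D$.

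Take any four points of $\operatorname{int}D$. After an affine change of coordinates they are $0<a<b<1$, and $\beta(0)=\beta(1)=0$. Use the abscissas
$$\varepsilon^{n-3},\dots,\varepsilon,\ a,\ b,\ 1,$$
with $M$ containing the indices of $a$ and $b$, and let $\varepsilon\to0$.

In the limit, the first $n-3$ heights are independent and uniform on $[-\lambda(0),\lambda(0)]$. One of these points is a vertex exactly when it is above all its predecessors or below all of them. The requirement that $M$ imposes on them therefore depends only on their relative order. It has positive probability and is independent of their maximum $y^+$ and minimum $y^-$.

Let $L^\pm$ be the line from $(0,y^\pm)$ to the last point. The joint law of $L^\pm$ does not depend on $t$. Put $\varphi=\lambda+t\beta-L^+$ and $\psi=\lambda-t\beta+L^-$. The pairs of heights for which the points over $a$ and $b$ are both vertices have area
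$$V(\varphi)+\varphi(a)\psi(b)+\psi(a)\varphi(b)+V(\psi),$$
where
$$V(\varphi)=\varphi(a)\varphi(b)-\frac{1-b}{2(1-a)}\varphi(a)^2-\frac a{2b}\varphi(b)^2 .$$
So $\lim F_x(t)$ is a quadratic polynomial whose $t^2$ coefficient is a positive multiple of
$$-\frac{1-b}{1-a}\beta(a)^2-\frac ab\beta(b)^2 .$$
Hence $\beta(a)=\beta(b)=0$, and $\beta$ is affine. This proves Theorem B, and with it the upper bound in Theorem A. ∎

### Proof of Theorem C

The set $H_f=\{(v,\zeta):f(v)>0,\ \zeta\le\Phi_s(f(v))\}$ is convex, and its sections at fixed $\zeta$ are bounded. The points $(X_i,\Phi_s(Z_i))$ have a density on $H_f$ that depends only on $\zeta$. Let $R$ be the ray of decreasing $\zeta$. Almost surely, $[f]_n(X_i)=Z_i$ exactly when the $i$-th point is a vertex of the convex hull of these points plus $R$.

Take as $y$ the coordinate along a direction $\theta\in\mathbb R^q$. Since $H_f+R\subset H_f$, the endpoints of the fibres of $H_f$ form an admissible pair. Integrating (4) against the density shows that the probability does not decrease under Steiner symmetrization of $f$ in direction $\theta$. This operation preserves $s$-concavity.

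Some sequence of Steiner symmetrals converges to $f^*$ in $L^1$ [14]. The uniform laws under their graphs then converge in total variation, which proves the theorem. ∎

## 4. Shaking in the plane

Now let $d=2$, $R=\{0\}$ and $M=[n]$, and write $Q_x=Q_{x,M}$. *Shaking* replaces $(u,\ell)$ by $(u-\ell,0)$. It preserves convexity and area.

**Theorem E.** *Let $n\ge4$, and let $x_1<\dots<x_n$ lie in the interior of the projection of $K$. Then*
$$Q_x(u,\ell)\ge Q_x(u-\ell,0).$$
*The inequality is strict if neither $u$ nor $\ell$ is affine on $[x_1,x_n]$.*

*Proof of the lower bound in Theorem A, given Theorem E.* By affine invariance, John's theorem and Blaschke's selection theorem, $P_n$ has a minimizer $K$.

If $K$ is not a triangle, it has four extreme points. Make a diagonal of their quadrilateral vertical. It lies over an interior point $x_*$ of the projection, and neither $u$ nor $\ell$ is affine in any neighbourhood of $x_*$. So Theorem E is strict whenever $x_1<x_*<x_n$. By (5), shaking strictly decreases $P_n$, a contradiction. Hence the minimizers are exactly the triangles. ∎

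The rest of the paper proves Theorem E.

### 4.1. One chain

Let $\mathcal C$ be the cone of nonnegative concave functions on $[0,1]$, and let $S\subset(0,1)$ have $m$ elements. The *gaps* of $S$ are the components of $(0,1)\setminus S$. Let $G(S)$ be the product of their lengths. We omit braces around singletons.

For $x\in S$, let $\Delta^S_xf$ be $f(x)$ minus the value at $x$ of the linear interpolation of $f$ between the neighbours of $x$ in $S\cup\{0,1\}$. **In this definition the values at $0$ and $1$ are taken to be zero.** Thus $\Delta_x^Sf$ depends only on $f|_S$, and it is nonnegative for $f\in\mathcal C$. Put
$$V_S(f)=\big|\{y\in\mathbb R^S:\ \Delta^S_xy\ge0\text{ and }y_x\le f(x)\text{ for all }x\in S\}\big| .$$
This is the volume of the concave chains from $(0,0)$ to $(1,0)$ that have abscissas $S$ and lie below $f$. Define also
$$W_S(f_1,\dots,f_m)=\sum_{(s_1,\dots,s_m)}\ \prod_{j=1}^m\Delta_{s_j}^{\{s_1,\dots,s_j\}}f_j ,\tag{6}$$
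where the sum runs over all orderings of $S$. Set $V_\emptyset=W_\emptyset=1$. The next lemma is a polarized form of the comb recursion in [8].

**Lemma 2.** *The multilinear form $W_S$ is symmetric, and $V_S(f)=W_S(f,\dots,f)/m!$ for $f\in\mathcal C$.*

*Proof.* First let $f$ lie in the open cone $U=\{f\in\mathbb R^S:\Delta^S_xf>0\text{ for all }x\}$. For $T\subset S$, let $V_{S|T}(f)$ be the volume, in the coordinates $S\setminus T$, of the chains below $f$ that equal $f$ on $T$. Thus $V_{S|S}=1$.

Concavity at a point of $T$ is automatic for a vector $y\le f$ with $y=f$ on $T$. Subtract the piecewise linear function that equals $f$ on $T$ and vanishes at $0$ and $1$. The set of chains becomes the intersection of a cone independent of $f$ with the half-spaces
$$y_x\le\Delta_x^{T\cup x}f,\qquad x\in S\setminus T.$$
The derivative of its volume with respect to one of these bounds is the volume of the corresponding face. Downward induction on $T$ therefore shows that $V_{S|T}$ is smooth on $U$, with directional derivatives
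$$\partial_hV_{S|T}=\sum_{x\in S\setminus T}(\Delta_x^{T\cup x}h)\,V_{S|T\cup x}.$$
Iterating gives $\partial_{f_m}\cdots\partial_{f_1}V_S=W_S(f_1,\dots,f_m)$. This proves symmetry. Homogeneity of degree $m$ gives the formula on $U$, and continuity extends it to $\overline U$, which contains the restrictions of $\mathcal C$. ∎

Put $A_S=W_S/G(S)$. By convention, $A_S=0$ when the number of arguments differs from $|S|$. Introduce the functions
$$\tau_a(x)=\min(a,x)\,(1-\max(a,x)),\qquad\alpha_0(x)=1-x,\qquad\alpha_1(x)=x .$$
We call $\tau_a$ a *tent*. For $x\in S$, let $h_x^S$ be the continuous function that is affine on each gap of $S$, equals $1$ at $x$, and vanishes at the other points of $S\cup\{0,1\}$.

**Lemma 3.** *Let $\mathbf f$ be a list of functions in $\mathcal C$, let $a\in(0,1)$, and let $S'\subset S$. Then*
$$A_S(\mathbf f,\tau_a)\ge\sum_{x\in S'}h_x^{S'}(a)\,A_{S\setminus x}(\mathbf f),$$
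*with equality if $S'=S$.*

*Proof.* We may assume that $\mathbf f$ has $|S|-1$ entries. Place $\tau_a$ first in (6). Since $\tau_a(x)=\tau_x(a)$, the left side equals $\sum_{x\in S}c_x\tau_x(a)$ with $c_x\ge0$. As a function of $a$, it is therefore concave, affine on the gaps of $S$, and zero at $0$ and $1$.

Now place $\tau_a$ last, and take $a=x\in S$. We have $\Delta_x^S\tau_x=G(S)/G(S\setminus x)$, and $\Delta^S_{x'}\tau_x=0$ for $x'\ne x$. So the left side equals $A_{S\setminus x}(\mathbf f)$ at $a=x$. The right side is thus the piecewise linear interpolant of the left side at $S'\cup\{0,1\}$. ∎

The equality case describes a random walker that starts at $a$ and removes the first point of $S$ it meets. This picture, used by Petrov [10] for mixed Eulerian numbers, suggested the induction in §5.

If $S=\{s_1<\dots<s_m\}$, then $\alpha_0=\tau_{s_1}/s_1$ and $\alpha_1=\tau_{s_m}/(1-s_m)$ on $S$. Write $f^{[k]}$ for $k$ copies of $f$. Repeated use of Lemma 3 gives
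$$A_S\big(\alpha_0^{[k]},\alpha_1^{[m-k]}\big)=\prod_{i\le k}\frac1{s_i}\ \prod_{i>k}\frac1{1-s_i}.\tag{7}$$

### 4.2. Two chains

Fix the following data:

- disjoint finite sets $\Omega,C\subset(0,1)$, whose elements we call *free sites* and *cuts*;
- a list of tents $\tau_{a_1},\dots,\tau_{a_J}$;
- integers $n_0,n_1\ge0$ with $J+n_0+n_1=|\Omega|+|C|$.

A *signing* $\chi$ assigns a sign to each tent in the list and to each cut. Let $\mathbf t^\pm$ and $C^\pm$ be the tents and the cuts of each sign. With $S^c=\Omega\setminus S$, define
$$\begin{aligned}Z(\chi)=\sum_{k_0=0}^{n_0}\sum_{k_1=0}^{n_1}\sum_{S\subset\Omega}\ &G(S\cup C)\,G(S^c\cup C)\ A_{S\cup C^+}\big(\mathbf t^+,\alpha_0^{[k_0]},\alpha_1^{[k_1]}\big)\\ &\times A_{S^c\cup C^-}\big(\mathbf t^-,\alpha_0^{[n_0-k_0]},\alpha_1^{[n_1-k_1]}\big).\end{aligned}\tag{8}$$
Reversing all signs does not change $Z$. Let $\chi_*$ be the signing in which **all tents are positive and all cuts are negative**.

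**Proposition 4.** *For every signing $\chi$, we have $Z(\chi)\ge Z(\chi_*)$.*

Only $C=\emptyset$ is needed for Theorem E. The cuts make the statement suitable for induction.

*Proof of Theorem E, given Proposition 4.* Normalize $x_1=0$ and $x_n=1$. Let $\Omega$ be the set of the other $m=n-2$ abscissas. Let $f$ be $u$ minus its chord over $[0,1]$, and let $g$ be the chord of $\ell$ minus $\ell$. Then $f,g\in\mathcal C$. Put $w_i=u(i)-\ell(i)>0$ for $i=0,1$.

Let the two end points have heights $u(0)-s_0$ and $u(1)-s_1$. Let $S$ be the set of abscissas of the points above the line joining them. As in [8],
$$Q_x(u,\ell)=\int_0^{w_0}\!\!\int_0^{w_1}\sum_{S\subset\Omega}V_S(f+s_0\alpha_0+s_1\alpha_1)\,V_{S^c}\big(g+(w_0-s_0)\alpha_0+(w_1-s_1)\alpha_1\big)\,ds_1\,ds_0 .$$
Shaking replaces $(f,g)$ by $(f+g,0)$ and does not change $w_0,w_1$.

By concavity, we can write $f=\sum_{a\in\Omega}p_a^+\tau_a$ and $g=\sum_{a\in\Omega}p_a^-\tau_a$ on $\Omega$, with $p_a^\pm\ge0$. Expand using Lemma 2 and
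$$\int_0^w\frac{s^k(w-s)^{k'}}{k!\,k'!}\,ds=\frac{w^{k+k'+1}}{(k+k'+1)!}.$$
The result is
$$Q_x(u,\ell)=\sum_{J+n_0+n_1=m}\frac{w_0^{n_0+1}w_1^{n_1+1}}{J!\,(n_0+1)!\,(n_1+1)!}\sum_{a\in\Omega^J}\ \sum_{\chi\in\{\pm\}^J}\Big(\prod_{i=1}^Jp_{a_i}^{\chi_i}\Big)Z(\chi),$$
where $Z$ is (8) with $C=\emptyset$. Since $\prod_i(p^+_{a_i}+p^-_{a_i})=\sum_\chi\prod_ip_{a_i}^{\chi_i}$, the same formula with $Z(\chi_*)$ in place of $Z(\chi)$ gives $Q_x(u-\ell,0)$. By Proposition 4, every term of the difference is nonnegative.

For strictness, collect the terms of the difference that have $n_0=n_1=0$ and exactly one negative tent. By (6), their sum is
$$w_0w_1\sum_{x\in\Omega}V_{\Omega\setminus x}(f)\,\big(g(x)-\Delta_x^\Omega g\big).$$
If $f$ and $g$ are nonzero, they are positive on $(0,1)$. Since $m\ge2$, every summand is then positive. ∎

## 5. Proof of Proposition 4

We use induction on the number $J$ of tents, for all choices of the other data.

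### 5.1. The case $J=0$

List $\Omega\cup C$ as $s_1<\dots<s_N$, where $N=n_0+n_1$. We may assume $N\ge1$. Encode $S$ by $\sigma\in\{\pm1\}^N$, with $\sigma_i=1$ exactly when $s_i\in S\cup C^+$.

**Step 1: the gap weights.** Call the gaps of $\Omega\cup C$ *elementary*. Expand $G(S\cup C)$ by writing each gap of $S\cup C$ as a sum of elementary gaps. A term chooses one elementary gap in each gap of $S\cup C$.

Let each site of $S^c$ in that gap point to its adjacent elementary gap on the side away from the chosen one. This identifies the terms with the assignments of left or right arrows to $S^c$ in which no two arrows point into the same elementary gap. The value of a term is $G(\Omega\cup C)$ divided by the product of the lengths pointed to.

Expand $G(S^c\cup C)$ in the same way and multiply. We get a sum over arrow assignments on all of $\Omega$, with weights independent of $S$. The only condition is that two sites pointing into the same elementary gap have opposite signs. Hence
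$$G(S\cup C)\,G(S^c\cup C)=\sum_{\mathcal M}b_{\mathcal M}\,\mathbf 1\big[\sigma_i\ne\sigma_{i+1}\text{ for all }\{i,i+1\}\in\mathcal M\big].\tag{9}$$
Here $\mathcal M$ runs over families of disjoint pairs $\{i,i+1\}$ with $s_i,s_{i+1}\in\Omega$. The numbers $b_{\mathcal M}\ge0$ depend on neither $S$ nor $\chi$.

**Step 2: a walk on $\mathbb Z$.** Consider a nonzero term of (8). Call a site *early* if it is among the first $k_0$ positive sites or among the first $n_0-k_0$ negative sites. Let $e_j$ be the number of early sites among $s_1,\dots,s_j$, and put $t_i=s_i/(1-s_i)$. By (7), the product of the two $A$-factors is
$$\prod_i\frac1{1-s_i}\prod_{i\text{ early}}\frac1{t_i}=\Big(t_N^{-n_0}\prod_i\frac1{1-s_i}\Big)\prod_{j<N}\Big(\frac{t_{j+1}}{t_j}\Big)^{e_j}.$$
Put $d_j=2k_0-n_0-\sum_{i\le j}\sigma_i$. If $j^\pm$ counts the sites of each sign among the first $j$, then
$$e_j=\min(k_0,j^+)+\min(n_0-k_0,j^-)=\tfrac12\Big(n_0+j-\max\big(|n_0-j|,|d_j|\big)\Big).$$
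The starting point $d_0$ ranges over $\{-n_0,-n_0+2,\dots,n_0\}$. The integer $k_1$ is determined by $k_0$ and $\sigma$, through $d_N=n_1-2k_1$. So the condition $0\le k_1\le n_1$ reads $|d_N|\le n_1$.

Define even functions, nonincreasing in $|d|$, by
$$v_j(d)=(t_j/t_{j+1})^{\max(|n_0-j|,|d|)/2}\quad(j<N),\qquad v_N(d)=\mathbf 1[|d|\le n_1].$$
By (9), it suffices to fix $\mathcal M$ and show that
$$\sum_{d_0}\sum_\sigma\prod_{j=1}^Nv_j(d_j)\tag{10}$$
is smallest when all cuts are negative. Here $\sigma$ agrees with $\chi$ on the cuts and has opposite signs on each pair of $\mathcal M$.

**Step 3: comparison.** For integers $c$ and $r\ge0$, let the *block* $I(c,r)$ be the indicator of $\{c-r,c-r+2,\dots,c+r\}$. Put $I(c,-1)=0$. Read from left to right, (10) is the total mass of a function obtained from $I(0,n_0)$ by operations of three types.

1. At an unpaired free site, replace $F$ by $F(\cdot-1)+F(\cdot+1)$.
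2. At a cut, translate $F$ by $+1$ if the cut is negative, and by $-1$ if it is positive.
3. Multiply $F$ by a nonnegative even function that is nonincreasing in $|d|$ on each parity class.

The factors $v_j$ are of type 3. So is the passage through a pair $\{j,j+1\}\in\mathcal M$, which multiplies by $v_j(d-1)+v_j(d+1)$.

Let $F_*$ and $F$ be the functions at the same stage for $\chi_*$ and $\chi$. They are supported on the same parity class. We claim that at each stage
$$F_*=\sum_i\gamma_i\,I(c_i,r_i),\qquad F\ge\sum_i\gamma_i\,I(c_i',r_i),\qquad\text{with }\gamma_i>0,\ \ |c_i'|\le c_i.\tag{11}$$
This holds initially. Type 1 preserves it, since it sends $I(c,r)$ to $I(c,r+1)+I(c,r-1)$. Type 2 preserves it, since $|c'\pm1|\le c+1$.

For type 3, it suffices to multiply by a centred block $I(0,\rho)$ of the current parity, because on the relevant finite range the multiplier is a nonnegative combination of these. Consider corresponding blocks $I(c,r)$ and $I(c',r)$.

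If $c+r\le\rho$, neither block changes. Otherwise $I(c,r)I(0,\rho)$ is either zero or a block $I(\rho-r',r')$ with right endpoint $\rho$. Since $|c'|\le c$, the block $I(c',r)I(0,\rho)$ has at least as many points. In the nonzero case it therefore dominates some $I(c'',r')$. That block lies in $[-\rho,\rho]$, so $|c''|\le\rho-r'$.

This proves (11). Summing over $\mathbb Z$ settles the case $J=0$.

### 5.2. A positivity lemma

**Lemma 5.** *Let $x\in\Omega$, $\Omega'=\Omega\setminus x$ and $a\in(0,1)$. There are numbers $c_{x,E}\ge0$, indexed by $E\subset\Omega'$, such that for all $S\subset\Omega'$,*
$$h_x^{S\cup x}(a)\,G(S\cup x\cup C)=\sum_{E\subset\Omega'\setminus S}c_{x,E}\,G(S\cup E\cup C).\tag{12}$$

*Proof.* Let $\mathcal K$ be the convex cone of functions of $S\subset\Omega'$ generated by
$$G_E(S)=\mathbf 1[S\cap E=\emptyset]\,G(S\cup E\cup C),\qquad E\subset\Omega'.$$
It is finitely generated, hence closed. We must show that the left side of (12) belongs to $\mathcal K$. By reflection, assume $a\ge x$.

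For $0<p\le q<1$, put $B_{p,q}(S)=0$ if $S$ meets $[p,q]$. Otherwise, let $B_{p,q}(S)$ be the product of the lengths of the pieces into which $S\cup C$ cuts $(0,p)$ and $(q,1)$.

**Step 1: $B_{x,q}\in\mathcal K$ for $x\le q<1$.** Put $X=\Omega'\cup C$. If $p,q\in X$, then $B_{p,q}$ is a positive multiple of $G_{\Omega'\cap[p,q]}$.

Suppose $p$ and $q$ lie in different gaps of $X$. On the product of these gaps, $B_{p,q}$ is affine in each of $p$ and $q$. It is therefore a convex combination of its four corner limits. Each of these is either identically zero or equal to $B_{p',q'}$ with $p',q'\in X$. Hence $B_{p,q}\in\mathcal K$.

Suppose $p$ and $q$ lie in the same gap $(p_-,p_+)$ of $X$. Let $(y_-,y_+)$ be the gap of $S\cup C$ that contains it. Then $B_{p,q}(S)=\Gamma_S(p,q)\,G(S\cup C)$, where
$$\Gamma_S(p,q)=\frac{(\min(p,q)-y_-)\,(y_+-\max(p,q))}{y_+-y_-}.$$
Let $\Gamma\ge0$ be the same expression with $p_\pm$ in place of $y_\pm$. It does not depend on $S$, and it vanishes at the corners of $[p_-,p_+]^2$.

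Both $\Gamma_S$ and $\Gamma$ equal $-|p-q|/2$ plus a function affine in each variable. Hence $\Gamma_S(p,q)-\Gamma(p,q)$ is a convex combination of the four corner values of $\Gamma_S$, with coefficients independent of $S$. At a corner with $p'\le q'$, the function $\Gamma_S(p',q')\,G(S\cup C)$ equals $B_{p',q'}(S)$ if $p',q'\in\Omega'$, and is identically zero otherwise. So again $B_{p,q}\in\mathcal K$.

Since $x\notin X$, this proves Step 1 for $q\notin X$. For $q\in X$, take a limit from the right.

**Step 2: the left side of (12) is a nonnegative mixture of the $B_{x,q}$.** Let $z$ be the first point of $S\cup\{1\}$ to the right of $x$. The left side of (12) is $h(z)B_{x,x}(S)$, where
$$h(z)=\frac{(z-a)_+}{z-x}.$$
This function is nondecreasing for $z>x$.

Let $b_1<\dots<b_r$ be the cuts to the right of $x$. Put $b_0=x$, $b_{r+1}=1$ and $z_j=\min(z,b_{j+1})$. Directly from the definition, for $q\in[b_j,b_{j+1})$,
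$$\frac{B_{x,q}(S)}{B_{x,x}(S)}=\kappa_j\,\mathbf 1[z>b_j]\,\frac{(z_j-q)_+}{z_j-b_j},\qquad\kappa_j=\prod_{i=0}^{j-1}(b_{i+1}-b_i)^{-1}.\tag{13}$$
Also,
$$h(z)=h(z_0)+\sum_{j=1}^r\mathbf 1[z>b_j]\,\big(h(z_j)-h(b_j)\big).\tag{14}$$
The first term is zero if $a\ge b_1$. Otherwise it is (13) with $j=0$ and $q=a$.

For $j\ge1$, put $\psi_j(t)=(t-b_j)(h(t)-h(b_j))$ for $t\ge b_j$. This function is nonnegative and vanishes at $b_j$. It is also convex. Indeed, $(t-b_j)h(t)$ is continuous, nonnegative, and zero up to $\max(a,b_j)$. Beyond that point it is an affine function plus the convex function $(a-x)(b_j-x)/(t-x)$.

Consequently $\psi_j(t)=\int(t-q)_+\,d\nu_j(q)$ on $[b_j,b_{j+1}]$, for a finite positive measure $\nu_j$ on $[b_j,b_{j+1})$. So the $j$-th term of (14) is the integral of (13) against $\nu_j/\kappa_j$. Multiply (14) by $B_{x,x}(S)$ and apply Step 1. ∎

### 5.3. The induction step

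Let $J\ge1$ and $a=a_J$. Since reversing all signs does not change $Z(\chi)$, we may assume that $\chi$ makes the last tent positive.

In each term of (8), apply Lemma 3 to the first $A$-factor, using the subset $S$ of $S\cup C^+$. In the resulting sum over $x\in S$, rename $S\setminus x$ as $S$ and apply (12). We obtain a sum over $x\in\Omega$ and over disjoint sets $E,S\subset\Omega\setminus x$.

Put $T=\Omega\setminus(x\cup E\cup S)$, so that the old set $S^c$ is $T\cup E$. The summand is
$$c_{x,E}\;G(S\cup E\cup C)\,G(T\cup E\cup C)\;A_{S\cup C^+}(\cdots)\,A_{T\cup E\cup C^-}(\cdots),$$
with the last tent removed and the other arguments unchanged. Apart from the factor $c_{x,E}$, this is a term of (8) for the free sites $\Omega\setminus(x\cup E)$ and the cuts $C\cup E$, with the new cuts negative.

Write $Z_{x,E}$ for the sum (8) with these new data, and $\chi_E$ for the induced signing. We have shown that
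$$Z(\chi)\ge\sum_{x,E}c_{x,E}\,Z_{x,E}(\chi_E).$$

The coefficients $c_{x,E}$ do not depend on the signing. For $\chi=\chi_*$ we have $C^+=\emptyset$, so Lemma 3 holds with equality. Moreover, the induced signing again has all tents positive and all cuts negative. Thus
$$Z(\chi_*)=\sum_{x,E}c_{x,E}\,Z_{x,E}(\chi_*).$$

Each $Z_{x,E}$ involves $J-1$ tents, so the induction hypothesis gives $Z(\chi)\ge Z(\chi_*)$. This proves Proposition 4, and hence Theorems E and A. ∎
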